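# Push-forwards under the Chevalley map are bounded and Hölder continuous in every characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a non-archimedean local field with ring of integers $O$, uniformizer $\varpi$ and residue field of size $q$. Let $G$ be a connected reductive $F$-group of rank $r$. Let $X$ be either $G$ or its Lie algebra $\mathfrak g$, and let
$$\chi:X\to C=X/\!/G$$
be the Chevalley map. We study the density of $\chi_*(f\,dx)$, where $f\in C_c^\infty(X(F))$ and $dx$ is a Haar measure.

### Previous results

In characteristic zero, boundedness of the density goes back to Harish-Chandra [HC1], and continuity follows from Aizenbud–Avni [AA]. In characteristic $p$, transfer principles [CGH] give results for unspecified large $p$. Beyond these, the best results I know are the following.

* For $\mathfrak{gl}_n$ with $p>n/2$, the density is bounded [AGKS1]. That paper conjectures boundedness for all $p$, and explains a gap in an earlier argument of Lemaire.
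* For $\mathfrak{gl}_n$ and all $p$, the density lies in $L^t$ for every $t<\infty$ [AAGKS1].
* For unitary groups and their Lie algebras with $p$ odd, the density lies in $L^t$ for every $t<\infty$. This is the main result of [AAGKS2], which relies on unpublished drafts.

### New results

Choose a finite extension $E/F$ splitting $G$, and a Borel subgroup $B=TU$ of $G_E$ with $T$ split and Weyl group $W$. Put $S=T$ if $X=G$, and $S=\operatorname{Lie}T$ if $X=\mathfrak g$. For a root $\alpha$, put $\delta_\alpha=\alpha-1$ in the first case and $\delta_\alpha=d\alpha$ in the second. Set
$$\delta=\prod_{\alpha>0}\delta_\alpha,\qquad D=\prod_{\alpha}\delta_\alpha .$$
When $X=G$ we make no assumption. When $X=\mathfrak g$ we assume:

**(L)** Every $d\alpha$ is nonzero, and $W$ acts faithfully on $\operatorname{Lie}T$.

This is automatic if $\operatorname{char}F\neq2$, by $\langle\alpha,\alpha^\vee\rangle=2$ and Minkowski's lemma. It holds for forms of $\mathrm{GL}_n$ in every characteristic.

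The Chevalley restriction theorem gives $C_E=S/W$ ([St, §6], [J, §7.12]). Let $\phi:S\to C_E$ be the quotient map. Let $S^\circ$ be the dense open set where $\delta\ne0$ and $W$ acts freely. Then $S^\circ\to C^\circ:=\phi(S^\circ)$ is étale.

For a nonzero translation-invariant top form $\omega_S$ on $S$, the section $D\,\omega_S^{\otimes2}$ descends to $C^\circ$. It defines a measure
$$\mu_{\rm can}=|D|^{1/2}|\omega_S|$$
on $C^\circ(F):=C(F)\cap C^\circ$, which we extend by zero to $C(F)$. This definition makes sense even if $C$ is singular. For a unitary Lie algebra, $\mu_{\rm can}$ is a Haar measure.

**Theorem A.** *Let $f\in C_c^\infty(X(F))$.*

1. *The measure $\chi_*(f\,dx)$ has bounded density with respect to $\mu_{\rm can}$.*
2. *Assume one of the following:*
   * *$X=G$, and the derived group of $G$ is simply connected;*
   * *$X=\mathfrak g$, and $G$ is a form of $\mathrm{GL}_n$;*
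   * *$X=\mathfrak g$, and $\operatorname{char}F$ is zero or very good for $G$.*

   *Then $C$ is smooth, and $\chi_*(f\,dx)$ has a compactly supported Hölder continuous density with respect to any smooth nowhere vanishing measure on $C(F)$.*

For unitary groups we obtain an explicit exponent.

**Theorem B.** *Let $G$ be a form of $\mathrm{GL}_n$ with $n\ge2$, for example a unitary group, in any characteristic. For $X=G$ or $\mathfrak g$, the density $\rho$ in Theorem A(2) satisfies, in local coordinates,*
$$|\rho(c)-\rho(c')|\le A\,|c-c'|^{1/n}\bigl(1+\bigl|\log|c-c'|\bigr|\bigr)^{n-2}.$$
*For $\mathfrak{gl}_n$, the exponent $1/n$ cannot be increased.*

Thus the $L^t$ conclusion of [AAGKS2] improves to Hölder continuity, characteristic 2 is allowed, and boundedness holds for all reductive groups. This also proves the conjecture of [AGKS1] mentioned above. I do not know whether the logarithm in Theorem B is needed.

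For $\mathfrak{gl}_n$ the bound is uniform in $F$.

**Corollary C.** *There is a constant $A_n$, depending only on $n$, such that at most $A_nq^{k(n^2-n)}$ matrices in $M_n(O/\varpi^k)$ have any given characteristic polynomial.*

The stated motivation of [AAGKS2] is to extend Harish-Chandra's integrability theorem [HC2] to positive characteristic. This is known under restrictions on $p$ (see [CGH], [T]) and for cuspidal representations of $\mathrm{GL}_n$ [AAGKS1]. In §6 we prove it in general by a separate argument.

**Theorem D.** *For every $F$ and $G$, the character of every irreducible smooth complex representation of $G(F)$ is represented by a locally integrable function.*

Theorem D uses two theorems from the preprint [AGKS2], which are stated in §6. Theorems A and B and Corollary C do not depend on any of the recent preprints.

### Method

The Grothendieck–Springer resolution gives charts on each regular semisimple fibre of $\chi$ in which the fibre measure is essentially $|dy_1\wedge\dots\wedge dy_N|$. The relevance of the Springer resolution was pointed out in [AGKS1].

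These charts are defined only over an extension $L/F$ that depends on the fibre, and infinitely many extensions can occur. We bound volumes in such a chart using only $[L:F]$, regardless of the ramification of $L$. The tool is Bézout's theorem, used as in classical Crofton-type volume bounds.

**Conventions.** We normalize $\operatorname{vol}(O)=1$ and $|\varpi|=q^{-1}$. The absolute value extends to $\bar F$, whose valuation ring is $\bar O$. Vectors carry the maximum norm. For a polynomial $h$, $\|h\|$ is the largest absolute value of a coefficient. A set of $\bar F$-points of an affine variety is *bounded* if every regular function is bounded on it. The constant $A$ may change from line to line.

## 2. Volume estimates

A *chart of complexity at most $d$* consists of:

* a smooth closed $F$-subvariety $Z\subset\mathbb A^m$ of pure dimension $N$;
* a finite extension $L/F$;
* an open immersion $\Psi:\mathbb A^N_L\to Z_L$.

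We require $m$, $[L:F]$ and the degrees of the coordinates of $\Psi$ to be at most $d$.

The set $M=Z(F)\cap\operatorname{im}\Psi$ is open in the $F$-analytic manifold $Z(F)$. The map $y=\Psi^{-1}:M\to L^N$ is $F$-analytic. Define a measure on $M$ by
$$\nu=|dy_1\wedge\dots\wedge dy_N|.$$
In local $F$-coordinates $t$ it equals $|\det(\partial y_i/\partial t_j)|\,dt$, where the determinant lies in $L$. Enlarging $L$ does not change $\nu$.

**Lemma 1.** *There is $A_d$, depending only on $d$, with the following property. For every such chart, all $g_1,\dots,g_N\in L[y]$ of degree at most $d$, and all real $r_i>0$,*
$$\int_{\{|g_i(y)|\le r_i\ \forall i\}}\Bigl|\det\frac{\partial g}{\partial y}\Bigr|\,d\nu\le A_d\,r_1\cdots r_N .$$
*In particular, $\nu\{|y|\le1\}\le A_d$.*

*Proof.* Like every finite-dimensional ultrametric normed space over $F$, the field $L$ has a basis $e_1,\dots,e_l$ with
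$$\Bigl|\sum a_je_j\Bigr|=\max_j|a_j||e_j|\qquad(a_j\in F);$$
see [We, II §1]. Write $g_i=\sum_jg_{ij}e_j$, where the $g_{ij}$ are $F$-polynomials of degree at most $d$ on $L^N\cong F^{Nl}$. On the domain of integration, $|g_{ij}|\le r_i/|e_j|$.

The measure being integrated is
$$|dg_1\wedge\dots\wedge dg_N|\le\sum_{\mathbf j}|e_{j_1}|\cdots|e_{j_N}|\;|dg_{1j_1}\wedge\dots\wedge dg_{Nj_N}|.$$
Fix $\mathbf j$. The map $g_{\mathbf j}=(g_{ij_i})_i:M\to F^N$ sends the domain into a box of volume at most $\prod_i r_i/|e_{j_i}|$. By change of variables, it suffices to bound, in terms of $d$, the number of points in a fibre $g_{\mathbf j}=b$ at which $dg_{\mathbf j}$ is invertible on the tangent space of $M$.

The set $y(M)\subset F^{Nl}$ is defined by $m(l-1)$ equations of degree at most $d$, expressing $\Psi(y)\in F^m$. At $y(x)$, the common kernel of their differentials is
$$\{v\in L^N:d\Psi(v)\in F^m\}.$$
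Now $d\Psi:L^N\to T_xZ\otimes_FL$ is an isomorphism, and $(T_xZ\otimes_FL)\cap F^m=T_xZ$. So this kernel is exactly $dy(T_xM)$.

Add the $N$ equations $g_{\mathbf j}=b$. At each point being counted, the resulting system has Jacobian of rank $Nl$. The point is therefore a nondegenerate solution of some subsystem of $Nl$ equations. By Bézout's theorem there are at most $2^{ml+N}d^{Nl}$ such points. ∎

**Lemma 2.** *Consider charts of complexity at most $d$ and polynomials $h\in L[y]$.*

*(a) For each $k$ there is $\varepsilon_k>0$ such that, if $\deg h\le k$ and $\|h\|=1$, then*
$$\nu\{|y|\le1,\ |h(y)|\le\eta\}\le A\eta^{\varepsilon_k}\qquad(\eta>0).$$

*(b) Suppose $h$ has total degree $k\ge1$ and degree at most one in each variable. Suppose also that the coefficient of $y_1\cdots y_k$ is $1$ and that $\|h\|\le R$. Then the same measure is at most $A\eta(1+|\log\eta|)^{k-1}$.*

*The constants depend only on $F,d,k$, and in (b) on $R$.*

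*Proof.* By Lemma 1 we may assume that $\eta$ is small.

(a) We use induction on $k$, for all $d$ simultaneously. For $k=0$ the set is empty.

First suppose $\|\partial_ih\|\ge\eta^{1/3}$ for some $i$. Apply Lemma 1 with $g_i=h$ and $g_j=y_j$ for $j\neq i$. It shows that the part of the set where $|\partial_ih(y)|\ge\eta^{2/3}$ has measure at most $A\eta^{1/3}$. The remaining part has measure at most $A\eta^{\varepsilon_{k-1}/3}$, by induction applied to $\partial_ih$ scaled to norm one.

Now suppose $\|\partial_ih\|<\eta^{1/3}$ for all $i$. In characteristic zero, all nonconstant coefficients of $h$ are then $O(\eta^{1/3})$. So the constant coefficient is a unit and the set is empty.

In characteristic $p$, collect the monomials whose exponents are all divisible by $p$. This gives
$$h=h_1^p+h_2,\qquad \|h_1\|=1,\quad \deg h_1<k,\quad \|h_2\|<\eta^{1/3},$$
with $h_1\in L^{1/p}[y]$. On our set, $|h_1(y)|\le\eta^{1/(3p)}$. Since $[L^{1/p}:L]=p$, induction with complexity $pd$ applies.

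(b) Put $h_i=\partial_1\cdots\partial_ih$. Then $h_0=h$, $h_k=1$, and $h_i$ does not involve $y_1,\dots,y_i$. Partition the set according to the largest $i$ with $|h_i(y)|\le\eta$. Necessarily $i<k$.

For $i<j<k$ we have $\eta<|h_j(y)|\le R$. Partition further into dyadic ranges $r_j/2<|h_j(y)|\le r_j$. There are $O((1+|\log\eta|)^{k-1})$ pieces in total. On each piece apply Lemma 1 to
$$g=(y_1,\dots,y_i,\ h_i,\dots,h_{k-1},\ y_{k+1},\dots,y_N).$$
Its Jacobian matrix is triangular, with determinant $h_{i+1}\cdots h_k$. So each piece has measure at most $A\eta$. ∎

## 3. Charts on the fibres of $\chi$

Fix a split model of $(G_E,B,T)$ over $O_E$, and representatives $\dot w\in G(O_E)$ of the elements of $W$. Let $U^-$ be the opposite unipotent group.

In the group case put $Y=U$ and $s*u=su$. In the Lie algebra case put $Y=\operatorname{Lie}U$ and $s*u=s+u$. Identify $U^-\times Y$ with $\mathbb A^N$ over $O_E$, where $N=\dim G-r$, and write $y=(v,u)$. Define
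$$\Psi_w:S\times\mathbb A^N\to X_E,\qquad \Psi_w(s,y)=\operatorname{Ad}(\dot wv)(s*u).$$
We have $\chi(\Psi_w(s,y))=\phi(s)$, because $s$ lies in the closure of the $T$-orbit of $s*u$.

Let $\omega_X$ be a nonzero translation-invariant top form on $X$. It is also invariant under $\operatorname{Ad}G$. We take $dx=|\omega_X|$.

**Lemma 3.**

*(a) There is $a\in E^\times$ with $\Psi_w^*\omega_X=a\,\delta(s)\,\omega_S\wedge dy_1\wedge\dots\wedge dy_N$.*

*(b) For each bounded $\Omega\subset X(\bar F)$ there is $R$ with the following property. If $x\in\Omega$, $s\in S^\circ(\bar F)$ and $\chi(x)=\phi(s)$, then $x=\Psi_w(s,y)$ for some $w$ and some $y$ with $|y|\le R$.*

*(c) Let $s\in S^\circ(\bar F)$ and $c=\phi(s)$. Then $\chi$ is smooth along $X_c=\chi^{-1}(c)$, and $\Psi_w(s,\cdot):\mathbb A^N\to X_c$ is an open immersion.*

*Proof.* (a) All nowhere vanishing top forms on affine space are proportional, so $dy_1\wedge\dots\wedge dy_N$ is an invariant form on $U^-\times Y$. By equivariance it suffices to compute at $\dot w=v=1$.

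Put $b=s*u$. In left-invariant frames, the differential of $(v,b)\mapsto\operatorname{Ad}(v)b$ sends $(\xi,\zeta)\in\operatorname{Lie}U^-\oplus\mathfrak b$ to
$$(\operatorname{Ad}(b^{-1})-1)\xi+\zeta,\qquad\text{respectively}\qquad[\xi,b]+\zeta .$$
Its determinant is that of the induced triangular map on $\mathfrak g/\mathfrak b$, which is $\delta(s)$.

For (b) and (c) we use three standard facts over $\bar F$.

* Every element of $X$ is conjugate to an element of $S*Y$.
* If $\delta(s)\ne0$, then $u'\mapsto\operatorname{Ad}(u')s$ is a bijection $U\to s*Y$. This follows by induction on the heights of roots.
* If $s\in S^\circ$, its stabilizer in $G(\bar F)$ is $T(\bar F)$. This follows from the previous fact and the Bruhat decomposition.

In particular, $X_c(\bar F)$ is the orbit of $s$.

(b) Write $x=\operatorname{Ad}(g)s$. The open sets $\dot wU^-B$ cover the special fibre of the integral model. Together with the Iwasawa decomposition, this gives
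$$G(\bar F)=G(\bar O)B(\bar F)=\bigcup_w\dot w\,U^-(\bar O)B(\bar F).$$
Hence $x=\operatorname{Ad}(\dot wv)(s*u)$ with $v\in U^-(\bar O)$. The element $s*u$ lies in the bounded set $\operatorname{Ad}(G(\bar O))\Omega$. Since $S*Y\cong S\times Y$ is closed in $X_E$, the coordinates of $u$ are bounded in terms of $\Omega$.

(c) By (a), $\Psi_w$ is étale on $S^\circ\times\mathbb A^N$. The composite $\chi\circ\Psi_w$ is smooth there, since $\phi$ is étale on $S^\circ$. The images cover $X_c$ by (b). So $\chi$ is smooth along $X_c$, and $\Psi_w(s,\cdot):\mathbb A^N\to X_c$ is étale.

This map is injective on geometric points. Indeed, its values are $\operatorname{Ad}(\dot wvu')s$, and the coset $vu'T$ determines $v$ and $u'$. An étale map that is injective on geometric points is an open immersion. ∎

## 4. Proof of Theorem A and Corollary C

### Boundedness

Fix a compact set $\Omega\subset X(F)$ and a closed embedding $X\subset\mathbb A^m$ over $F$. For $c\in C^\circ(F)$, let $\mu_c$ be the quotient measure $|\omega_X|/\mu_{\rm can}$ on $X_c(F)$. The complement of $\chi^{-1}(C^\circ)$ is null in $X(F)$. Hence $\chi_*(f\,dx)$ has density
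$$c\longmapsto\int_{X_c(F)}f\,d\mu_c$$
with respect to $\mu_{\rm can}$, for every bounded measurable $f$ supported in $\Omega$.

Let $c\in C^\circ(F)\cap\chi(\Omega)$, and choose $s\in\phi^{-1}(c)$. The point $s$ is rational over an extension $L$ with $[L:E]\le|W|$. Since $\phi$ is finite, $s$ lies in a bounded set independent of $c$.

The degrees in $y$ of the coordinates of $\Psi_w$ are bounded independently of $s$. By Lemma 3(c), the maps $\Psi_w(s,\cdot)$ are therefore charts on $X_c$ of uniformly bounded complexity. Let $\nu_w$ be the associated measures. By Lemma 3(a), on the $w$-th chart,
$$\mu_c=|a|\,|\delta(s)|\,|D(s)|^{-1/2}\,\nu_w\le A\,\nu_w. \tag{1}$$
The inequality holds because $\delta^2/D$ is $\pm1$ in the Lie algebra case and $\pm\prod_{\alpha>0}\alpha$ in the group case.

By Lemma 3(b), the regions $|y|\le R$ of these $|W|$ charts cover $\Omega\cap X_c(F)$. After rescaling $y$ by a fixed element of $F^\times$, we may take $R=1$. Lemma 1 and (1) now bound $\mu_c(\Omega\cap X_c(F))$ independently of $c$. This proves Theorem A(1).

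For Corollary C, take $X=\mathfrak{gl}_n$ and $\Omega=M_n(O)$. With the standard forms and coordinates we have $E=F$, $R=1$ and $a=\pm1$, and the complexity is bounded in terms of $n$. The Jacobian of the elementary symmetric functions is $\pm\delta$, so $\mu_{\rm can}$ is the standard Haar measure on $F^n$. Thus the density of $\chi_*(1_\Omega dx)$ is at most some $A_n$. Integrating over a coset of $\varpi^kO^n$ proves the corollary.

### Mass near the critical locus

In each case of Theorem A(2), the following holds after enlarging $E$.

**(R)** There are invariants $\chi_1,\dots,\chi_r$ identifying $C_E$ with an open subset of $\mathbb A^r$. For every $s\in S(\bar F)$, the set $s*Y$ contains a point where $\chi$ is smooth.

In the group case, take the traces of representations whose highest weights lift the fundamental weights, together with a basis of the characters of $G/G_{\rm der}$. These identify $C_E$ with a product of copies of $\mathbb A^1$ and $\mathbb G_m$ [St, §6]. Their differentials are independent at regular elements, by [St, Theorem 1.5] applied to $G_{\rm der}$. The element $su$ is regular when $u\in U$ is regular unipotent in the connected centralizer of $s$ [St, §3].

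In the Lie algebra cases, there is a regular nilpotent $e\in Y$ and an affine subspace through $e$ that maps isomorphically onto $C_{\bar F}$. This is the space of companion matrices for $\mathfrak{gl}_n$, and the Kostant section in very good characteristic [Ri, §3.2] or characteristic zero. So $\chi$ is smooth at $e$. Its smooth locus is open and stable under scaling. It therefore contains $e+\lambda s$ for some $\lambda\ne0$, and hence contains $s+\lambda^{-1}e$.

Now assume (R). Put $\omega_C=d\chi_1\wedge\dots\wedge d\chi_r$, and write $\phi^*\omega_C=j\,\omega_S$. Near a point where $\chi$ is smooth, we can write $\omega_X=\chi^*\omega_C\wedge\theta$ with $\theta$ regular. Pulling back by $\Psi_1$ and using Lemma 3(a) and (R), we see that $\delta/j$ is regular at every point of $S$. Therefore
$$\mu_{\rm can}\le A|\omega_C|\quad\text{on compact subsets of }C(F). \tag{2}$$

Let $J_1,\dots,J_t\in E[X]$ be the components of $\chi^*\omega_C$ in an invariant frame, and put $J=\max_i|J_i|$. Regard the $J_i(\Psi_w(s,y))$ as polynomials in $y$. By (R), their coefficients have no common zero on $S$, so they generate the unit ideal of $E[S]$. Hence
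$$\max_i\|J_i(\Psi_w(s,\cdot))\|$$
is bounded away from zero when $s$ lies in a bounded set.

Apply Lemma 2(a) to a polynomial attaining this maximum, scaled to norm one. Together with (1), this gives $\varepsilon>0$ such that
$$\mu_c\{x\in\Omega\cap X_c(F):J(x)\le\eta\}\le A\eta^\varepsilon
\qquad(c\in C^\circ(F),\ \eta>0). \tag{3}$$

### Hölder continuity

Partition the support of $f$ into small coordinate balls. This reduces us to the push-forward of Haar measure under $\chi:O^{\dim X}\to O^r$, where $\chi$ is given by convergent power series with coefficients in $O$.

Let $J'(x)$ be the largest absolute value of an $r\times r$ minor of $d\chi(x)$ in these coordinates. It is comparable to $J(x)$. Put $\Omega_k=\{J'=q^{-k}\}$. These sets cover the ball up to a null set, and $\Omega_k$ is a union of cosets of $\varpi^{k+1}O^{\dim X}$.

Let $x_0\in\Omega_k$ and $\Lambda=d\chi(x_0)$. Cramer's rule gives an integral matrix $\Lambda'$ with $\Lambda\Lambda'=\varpi^kI$. For a vector $Q$ of integral convergent power series, Taylor expansion gives
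$$\begin{aligned}\chi(x_0+\varpi^{k+1}z)&=\chi(x_0)+\varpi^{k+1}\Lambda z+\varpi^{2k+2}Q(z)\\&=\chi(x_0)+\varpi^{k+1}\Lambda\bigl(z+\varpi\Lambda'Q(z)\bigr).\end{aligned}$$
The map $z\mapsto z+\varpi\Lambda'Q(z)$ is a bijective isometry of $O^{\dim X}$, so it preserves Haar measure. Also $\Lambda O^{\dim X}\supset\varpi^kO^r$. Hence $\chi_*(1_{\Omega_k}dx)$ has a density $\rho_k$ that is invariant under translation by $\varpi^{2k+1}O^r$.

By (2) and (3), $0\le\rho_k\le Aq^{-k\varepsilon}$ almost everywhere. Since $\rho_k$ is locally constant, this holds everywhere. So $\rho=\sum_k\rho_k$ converges uniformly. If $|c-c'|=q^{-l}$, the terms with $2k+1\le l$ agree at $c$ and $c'$. Therefore
$$|\rho(c)-\rho(c')|\le\sum_{k\ge l/2}\sup\rho_k\le Aq^{-l\varepsilon/2}. \tag{4}$$
This proves Theorem A(2). ∎

## 5. Proof of Theorem B

### The upper bound

Identify $G_E$ with $\mathrm{GL}_n$. Take the $\chi_i$ to be the coefficients of the characteristic polynomial, and use matrix entries as coordinates on $Y$.

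The differential of $\det(t-x)$ is $\xi\mapsto-\operatorname{tr}(\operatorname{adj}(t-x)\xi)$. The coefficients of $\operatorname{adj}(t-x)$ are obtained from $1,x,\dots,x^{n-1}$ by a unitriangular transformation. So, on bounded sets, $J(x)$ is comparable to the norm of
$$1\wedge x\wedge\dots\wedge x^{n-1}\in\textstyle\bigwedge^nM_n(\bar F).$$
This norm changes by a bounded factor under conjugation by a bounded set of elements. We may therefore estimate it at the upper triangular matrix $b=s*u$, whose diagonal entries $s_1,\dots,s_n$ are distinct.

Two coordinates of $1\wedge b\wedge\dots\wedge b^{n-1}$ are the determinant with rows $e_1^{T}b^i$ and the determinant with columns $b^ie_n$, for $0\le i<n$. Their product is
$$\det\bigl(e_1^Tb^{i+i'}e_n\bigr)_{0\le i,i'<n}=\pm\prod_{j=1}^nh_j,
\qquad h_j:=\operatorname{adj}(s_j-b)_{1n}.$$
To check this identity, substitute the spectral decomposition
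$$b^k=\sum_js_j^k\,\frac{\operatorname{adj}(s_j-b)}{\prod_{i\ne j}(s_j-s_i)}.$$
The square of the Vandermonde determinant then cancels the denominators.

It follows that $J\le\eta$ implies $|h_j|\le A\eta^{2/n}$ for some $j$.

Up to sign, $h_j$ is the minor of $s_j-b$ obtained by deleting the last row and the first column. It has degree at most one in each entry of $u$, and total degree $n-1$. The coefficient of $u_{12}u_{23}\cdots u_{n-1,n}$ is $\pm1$ in the Lie algebra case and $\pm s_1\cdots s_{n-1}$ in the group case. For $s$ in a bounded subset of $S$, this coefficient is bounded away from zero and all coefficients are bounded above.

Lemma 2(b) thus improves the right side of (3) to
$$A\eta^{2/n}(1+|\log\eta|)^{n-2}.$$
Hence $\sup\rho_k\le Aq^{-2k/n}(1+k)^{n-2}$. The first inequality in (4) gives the asserted modulus of continuity.

### Sharpness

For a monic polynomial $Q$ of degree $n-1$, let $x_Q$ be its companion matrix, with $x_Qe_i=e_{i+1}$ for $i<n-1$. Consider the affine space $\mathcal S$ of matrices
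$$x=\begin{pmatrix}x_Q&ue_1\\ we_{n-1}^T&z\end{pmatrix},\qquad u,w,z\in F.$$
On it, $\det(t-x)=(t-z)Q(t)-uw$.

Let $e\in\mathcal S$ be the point with $Q=t^{n-1}$ and $u=w=z=0$. Checking each of the four blocks gives $[\mathfrak g,e]+T_e\mathcal S=\mathfrak g$. So conjugation $\mathrm{GL}_n(O)\times\mathcal S_a\to\mathfrak g(F)$ is a submersion for some $a\geq1$, where $\mathcal S_a$ consists of the points congruent to $e$ modulo $\varpi^a$.

This submersion pushes Haar measure to $f\,dx$ for some $f\in C_c^\infty(\mathfrak g(F))$. With suitable normalization, $\chi_*(f\,dx)$ is the push-forward of Haar measure on $\mathcal S_a$.

For $u,w\in\varpi^aO$, the product $\tau=uw$ has density $(1-q^{-1})\max(0,\operatorname{val}\tau-2a+1)$. For fixed $z$, the map $(Q,\tau)\mapsto P=(t-z)Q-\tau$ preserves measure, and $\tau=-P(z)$. So for $P\equiv t^n\pmod{\varpi^a}$,
$$\rho(P)=(1-q^{-1})\int_{\varpi^aO}\max\bigl(0,\operatorname{val}P(z)-2a+1\bigr)\,dz .$$
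The right side is continuous in $P$, because the integrands are uniformly bounded in $L^2$. The formula therefore holds at every such $P$.

Take $P_k=t^n-\varpi^{nk+1}$. Then $\operatorname{val}P_k(z)=\min(n\operatorname{val}z,\,nk+1)$. For large $k$ we obtain
$$\rho(t^n)-\rho(P_k)\ge(1-q^{-1})q^{-k-1},\qquad \|t^n-P_k\|=q^{-nk-1}.$$
This rules out every Hölder exponent larger than $1/n$. ∎

## 6. Proof of Theorem D

The use of the building to estimate characters follows Meyer–Solleveld [MS2]. The reduction to tempered representations is standard, and is also the route proposed in [AGKS2].

### Notation and quoted results

Fix a special vertex $o$ of the reduced Bruhat–Tits building. Let $K$ be the corresponding special maximal compact subgroup, and let $K_m=G_{o,m}$ be the Moy–Prasad subgroups. Write $e_H$ for averaging over a compact open subgroup $H$. We regard $D$ as a conjugation-invariant function on $G$.

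For points $y,y'$ of the building put $\ell(y,y')=\max_\alpha|\alpha(y-y')|$. This is computed in any apartment containing both points, with $\alpha$ running over the non-divisible relative roots.

Let $(\pi,V)$ be irreducible and tempered, with character $\Theta$. Let $\Omega\subset G(F)$ be compact and bi-$K$-invariant. We use the following results.

**(F1)** [AGKS2, Theorem B] There are $v_0\in V$ and $c>0$ such that, for all $m\ge1$, the space $V^{K_m}$ lies in the span of the vectors $\pi(g)v_0$ with $\ell(o,go)\le cm$.

**(F2)** [AGKS2, Theorem D] There is $c>0$ such that $\Theta$ is constant on $xK_m$ whenever $x\in\Omega$, $D(x)\ne0$ and $m\ge c(1+\max(0,\operatorname{val}D(x)))$.

**(F3)** ([MS1]; [BKV, §1.7]) Fix an integer $i\ge0$, and put $e_\sigma=e_{G_{\sigma,i+}}$ for each facet $\sigma$. For a finite convex subcomplex $\Sigma$, the element
$$u_\Sigma=\sum_{\sigma\in\Sigma}(-1)^{\dim\sigma}e_\sigma$$
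satisfies $u_\Sigma e_y=e_y$ for every vertex $y\in\Sigma$.

**(F4)** ([Wa, §§I.1, II.1]; [CHH]) Harish-Chandra's function $\Xi$ is positive, bi-$K$-invariant and invariant under inversion. It satisfies
$$\int_K\Xi(gkg')\,dk=\Xi(g)\Xi(g'),\qquad |KgK/K|\,\Xi(g)^2\le A(1+\ell(o,go))^d$$
for some $d$. Every smooth matrix coefficient of $\pi$ is $O(\Xi)$.

We also use the Cartan decomposition in the following form. For a suitable minimal parabolic $F$-subgroup $P$, put $P_1=P(F)\cap K$. Every double coset of $K$ has a representative $a$ with $a^{-1}P_1a\subset K$. Modulo the centre, the number of double cosets with $\ell(o,ao)\le R$ grows polynomially in $R$.

### Two lemmas

**Lemma 4.** *There are $A,\varepsilon>0$ such that, for all $x\in\Omega$ and $\eta>0$,*
$$\operatorname{vol}\{b\in P_1:|D(xb)|\le\eta\}\le A\eta^\varepsilon,$$
*where $P_1$ carries its probability Haar measure.*

*Proof.* Work over $\bar F$ and choose $B\subset P$. The Bruhat cell $BxB$ contains some $v\in U^-$: multiply nontrivial elements of the negative simple root groups along a reduced word. For regular $s\in T$ we have $sv\in BxB$ and $D(sv)=D(s)\ne0$. Every element of $BxB$ is conjugate to an element of $xB$.

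So $b\mapsto D(xb)$ is not identically zero on $P$. As $P$ is smooth and connected, its analytic germ at every point of $P_1$ is nonzero.

Near any $(x_0,b_0)\in\Omega\times P_1$, choose coordinates $b_1,b_2,\dots$ on $P_1$ such that $D(x_0b)$ is not identically zero on the $b_1$-axis. Weierstrass preparation writes $D(xb)$ as a unit times a monic polynomial in $b_1$, whose coefficients are analytic in $x,b_2,\dots$. A monic polynomial of degree $k\ge1$ has absolute value at most $\eta$ on a set of measure at most $k\eta^{1/k}$. Fubini's theorem and compactness finish the proof. ∎

For a positive integer $R$, let $\Sigma_R=\{y:\ell(o,y)\le R\}$. This is a finite subcomplex, since $o$ is special.

It is also convex. Given $y\in[y',y'']$, choose an apartment containing this segment and a closed chamber of that apartment containing $y$. Retract the building, with centre this chamber, onto an apartment containing the chamber and $o$. The retraction fixes $o$ and $y$, keeps the segment straight, and does not increase $\ell$. Hence $\ell(o,y)\le\max(\ell(o,y'),\ell(o,y''))$.

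Choose $i$ in (F3) so that $G_{o,i+}$ fixes $v_0$. Put
$$\Phi_R(x)=\operatorname{tr}\bigl(\pi(x)u_{\Sigma_R}\bigr),\qquad \Omega(\eta)=\{x\in\Omega:|D(x)|\le\eta\}.$$

**Lemma 5.** *There are $A,d'$ such that $\int_{\Omega(\eta)}|\Phi_R|\,dx\le AR^{d'}\eta^\varepsilon$ for all $R$ and $\eta$.*

*Proof.* Let $\mathcal T$ be the finite $K$-stable set of facets of the closed chambers containing $o$. Every facet of $\Sigma_R$ is $g\tau$ with $\tau\in\mathcal T$ and $\ell(o,go)\le R+A$. By (F4),
$$|\operatorname{tr}(\pi(x)e_{g\tau})|=|\operatorname{tr}(\pi(g^{-1}xg)e_\tau)|\le A\,\Xi(g^{-1}xg).$$
The set $\Omega(\eta)$ is invariant under conjugation by $K$. Therefore
$$\int_{\Omega(\eta)}|\Phi_R|\,dx\le A\sum_a|KaK/K|\int_{\Omega(\eta)}\Xi(a^{-1}xa)\,dx,$$
where $a$ runs over Cartan representatives modulo the centre with $\ell(o,ao)\le R+A$.

The function $x\mapsto\Xi(a^{-1}xa)$ is right $P_1$-invariant. Averaging over $P_1$ and applying Lemma 4 and (F4), we get
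$$\int_{\Omega(\eta)}\Xi(a^{-1}xa)\,dx\le A\eta^\varepsilon\int_\Omega\Xi(a^{-1}xa)\,dx
=A\eta^\varepsilon\,\Xi(a)^2\int_\Omega\Xi(x)\,dx .$$
Both $|KaK/K|\,\Xi(a)^2$ and the number of representatives $a$ are bounded by polynomials in $R$. ∎

### Tempered representations

Let $\Theta_m(x)=\operatorname{tr}(\pi(x)e_{K_m})$, the average of $\Theta$ over $xK_m$. Let $Z_m$ be the union of the cosets $xK_m\subset\Omega$ on which $\Theta$ is not constant. Then $\Theta_{m+1}=\Theta_m$ on $\Omega\setminus Z_m$. By (F2), $Z_m\subset\Omega(Aq^{-m/c})$.

By (F1) and (F3), there is $R\le Am$ such that $u_{\Sigma_R}$ acts as the identity on $V^{K_{m+1}}$. Since $\pi$ is unitary and $u_{\Sigma_R}$ is self-adjoint, we have $e_{K_j}u_{\Sigma_R}=e_{K_j}$ on $V$ for $j=m,m+1$. So for these $j$, $\Theta_j(x)$ is the average of $\Phi_R$ over $xK_j$. Lemma 5 gives
$$\|\Theta_{m+1}-\Theta_m\|_{L^1(\Omega)}\le2\int_{Z_m}|\Phi_R|\,dx\le Am^{d'}q^{-\varepsilon m/c}.$$
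The right side is summable, so $\Theta_m$ converges in $L^1(\Omega)$. For every test function $f$, we have $\Theta(f)=\int f\,\Theta_m\,dx$ for large $m$. Hence the limit represents $\Theta$ on $\Omega$.

### General representations

By the Langlands classification [Re, VII.4], every irreducible character is an integer combination of characters of parabolically induced representations. Each is induced from a parabolic subgroup $MN$ and an unramified twist $\tau$ of an irreducible tempered representation of $M(F)$. The induced character is [vD]
$$f\longmapsto\int_K\int_{M(F)}\int_{N(F)}f(kmnk^{-1})\,\delta_{MN}^{1/2}(m)\,\Theta_\tau(m)\,dn\,dm\,dk,$$
where $\delta_{MN}$ is the modulus character.

We have shown that $\Theta_\tau$ is locally integrable. The map $(k,m,n)\mapsto kmnk^{-1}$ is proper, so this distribution is a Radon measure. The map is a submersion outside the null set where $\operatorname{Ad}(m^{-1})-1$ is singular on $\mathfrak g/\operatorname{Lie}(MN)$. The measure is therefore absolutely continuous, and so has a locally integrable density. ∎
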